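\documentclass[12pt, leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\vp}{\varphi}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\step}[1]{\par\underline{Step #1}:}

\begin{document}
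\title{A criterion for geometricity of\\ unit-root $F$-isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth variety over a finite field and let $\cL$ be a unit-root convergent $F$-isocrystal on $X$, that is, a $p$-adic representation of $\pi_1(X)$. We prove that $\cL$ is the unit-root part of an overconvergent $F$-isocrystal if and only if its underlying isocrystal embeds in an overconvergent isocrystal, on which no Frobenius structure is required. We also construct the smallest such $F$-isocrystal directly from $\cL$. Over finite fields, this gives answers to questions of Tsuzuki and Kramer-Miller. As an application, we show that the unit roots of any holonomic power series satisfying Dwork's congruences are Weil numbers at almost all points.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $X$ be a smooth variety over a finite field of characteristic $p$. By a theorem of Katz and Crew \cite{crew}, the $p$-adic representations of $\pi_1(X)$ correspond to the unit-root convergent $F$-isocrystals on $X$. Most of them have nothing to do with algebraic geometry, in contrast to what Lafforgue \cite{lafforgue} proved for $\ell$-adic sheaves on curves. Let us call a unit-root object $\cL$ \emph{geometric} if it is the unit-root part of an overconvergent $F$-isocrystal $\cE$. By this we mean that $\cL$ is a subobject of the convergent $F$-isocrystal $\wh{\cE}$ attached to $\cE$ and that all the slopes of $\wh{\cE}/\cL$ are positive.

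Kramer-Miller \cite[1.1]{km} and Tsuzuki \cite[1.4]{tsuzukimin} asked which $\cL$ are geometric. This is the problem of Fontaine and Mazur for function fields in the case $\ell=p$. (Tsuzuki also requires $\wh{\cE}$ to have a slope filtration, which is automatic on a dense open subset.) Tsuzuki asked two further questions: how an irreducible $\cE$, or just its rank, can be recovered directly from $\cL$, and whether geometricity can be read off from the growth of ramification. Several necessary conditions for geometricity are known: logarithmic decay (Dwork--Sperber \cite{ds}), meromorphy of the $L$-function (Wan \cite{wan}) and bounds on ramification breaks (Kramer-Miller \cite{km}). Moreover, Tsuzuki \cite{tsuzukimin} and D'Addezio \cite{daddezio} proved that an irreducible $\cE$ is determined by $\cL$ when it exists. As for existence, finite local monodromy makes $\cL$ itself overconvergent (see \cite{tsuzukicurve} for curves), but we know of no earlier general criterion which allows infinite local monodromy.

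In this paper, we prove that geometricity is a property of the differential equation of $\cL$ alone. More precisely, Theorem \ref{main} states that the following conditions are equivalent for each $r\in\N$.
\begin{enumerate}
\item[(1)] $\cL$ is the unit-root part of an overconvergent $F$-isocrystal on $X$ of rank at most $r$.
\item[(2)] Zariski locally on $X$, the isocrystal underlying $\cL$ embeds in $\wh{\cM}$ for some overconvergent isocrystal $\cM$ of rank at most $r$.
\end{enumerate}
If we allow $X$ to shrink, $\cM$ may be replaced by an arbitrary algebraic integrable connection, with no convergence condition (Theorem \ref{holonomic}). So $\cL$ is generically geometric as soon as its solutions satisfy some linear differential system with algebraic coefficients. Note that $\cM$ need not have a Frobenius structure (Remark \ref{example}), and that the functor $\cM\mapsto\wh{\cM}$ is not fully faithful \cite{abeff}. The $F$-isocrystal in (1) has to be constructed anew.

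To construct it, we attach to $N=\cL^{\vee}$ an explicit submodule $H(N)\subseteq N$, defined by means of the Dwork operator $\psi$. We show that (1) and (2) are also equivalent to the finiteness of $H(N)$, and that the dual of $H(N)$ is then the smallest $\cE$. This answers the question on recovery (Corollary \ref{recover}). The question on ramification has a negative answer (Proposition \ref{ramification}).

As an application, let $f\in 1+x\Z_p[[x]]$ be a solution of a linear differential equation with polynomial coefficients, and assume that $f$ satisfies Dwork's congruences. Then $f(x)/f(x^p)$ can be evaluated at Teichm\"uller points, and one obtains `unit roots' exactly as for the Legendre family. We prove that they are Weil numbers at all but finitely many points (Theorem \ref{weil}). Nothing is assumed on the origin, the singularities or the exponents of the equation.

Some of our tools come from earlier work. The idea of viewing an overconvergent object inside its maximal slope quotient is due to de Jong \cite{dejong} and was developed in \cite{kedlayaff}, \cite{tsuzukimin}, \cite{daddezio}. The definition of $H(N)$ is modelled on Colmez's module $D^{\sharp}$ \cite{colmez} and on Anderson's nucleus \cite{anderson}, and the overconvergence of $\psi$-invariant elements goes back to Cherbonnier--Colmez \cite{cc}. Shiho \cite[2.1]{shiho} proved that generic convergence of a connection implies its overconvergence, after a reduction by Kedlaya's \'etale covers of affine space. We use the same reduction, and our estimate \eqref{key} is a quantitative statement of the same kind for Wronskians. The main new point is the finiteness theorem, Theorem \ref{finite}. We treat only finite base fields, because we use the local compactness of the coefficient field.

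The first section fixes the notation. In the second section we define $H(N)$ and prove its minimality, and in the third we prove the finiteness theorem. The criterion is deduced in the fourth section. The fifth section contains the applications.

\section{Preliminaries}

We fix a finite extension $K$ of $\Q_p$ with ring of integers $O_K$, uniformizer $\pi$ and residue field $k=\F_q$, and we normalize the absolute value by $|p|=p^{-1}$. A variety is a connected separated $k$-scheme of finite type and of positive dimension. Isocrystals have coefficients in $K$, and Frobenius structures are $K$-linear and refer to the $q$-th power map. Unless otherwise stated, `slopes' means generic slopes.

Let $V$ be a dense open subset of a smooth variety $X$. We will use the following known facts.
\begin{enumerate}
\item[(F1)] Restriction from $X$ to $V$ is fully faithful on overconvergent $F$-isocrystals and on convergent $F$-isocrystals \cite[5.3]{kedlayanotes}.
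\item[(F2)] If $\cE$ is an overconvergent $F$-isocrystal on $X$, every subobject of $\cE|_V$ extends to a subobject of $\cE$ \cite[5.3.1]{kedlayaI}. Hence the same holds for subquotients.
\item[(F3)] If the generic slopes of a convergent $F$-isocrystal are all negative, so are its slopes at every point. This follows from the specialization theorem \cite[2.3.1]{katz}.
\end{enumerate}

For a series $a=\sum_{\gamma\in\Z^d}a_\gamma x^\gamma$ over $K$ and $s\geq 0$, we put
$$\|a\|_s:=\sup_\gamma |a_\gamma|e^{s|\gamma|},\qquad |a|:=\|a\|_0,$$
where $|\gamma|:=\sum_i|\gamma_i|$. Let $\wh A$ be the ring of series with $a_\gamma\to0$, and let $A\subseteq\wh A$ be the subring of those with $\|a\|_s<\infty$ for some $s>0$. Their subrings $\wh A^\circ$, $A^\circ$ defined by $|a|\leq1$ are noetherian. Let $E$ be the completion of the fraction field of $A$ for $|\cdot|$. Topological terms always refer to $|\cdot|$. Since $K$ is locally compact, \emph{the set $\{a \mid \|a\|_s\leq C\}$ is compact} for any $s>0$ and $C>0$.

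We put $\theta_i:=x_i\,\partial/\partial x_i$ and $\binom{\theta}{\alpha}:=\prod_i\binom{\theta_i}{\alpha_i}$ for $\alpha\in\N^d$. We also put $\vp(a):=\sum a_\gamma x^{q\gamma}$ and $\psi(a):=\sum a_{q\gamma}x^\gamma$. The norm $\|\cdot\|_s$ is submultiplicative, and for $0\leq\lambda\leq1$ we have
\begin{equation}\label{norms}
\|a\|_{\lambda s}\leq|a|^{1-\lambda}\|a\|_s^{\lambda},\qquad
\|\psi^na\|_s\leq\|a\|_{s/q^n},\qquad
\|\tbinom{\theta}{\alpha}a\|_s\leq\|a\|_s.
\end{equation}

A $\nabla$-module over $A$ or $\wh A$ is a finitely generated module with an integrable connection. It is automatically projective. For a $\nabla$-module $M$ over $A$ we write $\wh M:=\wh A\otimes_AM$. We call $M$ convergent if $|\binom{\theta}{\alpha}u|\eta^{|\alpha|}\to0$ for all $u\in\wh M$ and $\eta<1$, where $|\cdot|$ is a Banach norm on $\wh M$. This property passes to quotients.

A $(\vp,\nabla)$-module is a $\nabla$-module $P$ with a horizontal isomorphism $\vp^*P\cong P$. It carries the Dwork operator $\psi$, defined by $\psi(a\vp(u)):=\psi(a)u$. We have $\psi(\vp(a)u)=a\psi(u)$, $\theta_i\vp=q\vp\theta_i$ and $\psi\theta_i=q\theta_i\psi$. If we put $\Gamma_n:=\{0,\dots,q^n-1\}^d$, then $P=\bigoplus_{\gamma\in\Gamma_n}x^{-\gamma}\vp^n(P)$, and the decomposition of $u\in P$ is
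\begin{equation}\label{decomp}
u=\sum_{\gamma\in\Gamma_n}x^{-\gamma}\vp^n(\psi^n(x^\gamma u)).
\end{equation}
For a unit-root $(\vp,\nabla)$-module $N$ over $\wh A$, we always fix a finite projective $\wh A^\circ$-lattice $N^\circ$ with $\vp^*N^\circ=N^\circ$ and use the norm with unit ball $N^\circ$. Then the above direct sum is orthogonal and $\vp$ is isometric.

\begin{lemma}\label{lattice}
Let $P$ be a $(\vp,\nabla)$-module over $A$ $($resp.\ $\wh A)$ with slopes $\leq0$. Then $P$ has a finitely generated $\psi$-stable lattice $P^\circ$ over $A^\circ$ $($resp.\ $\wh A^\circ)$. Generators $u_j$ of such a lattice satisfy $u_j=\sum_lb_{jl}\vp(u_l)$ for some $b_{jl}$ in $A^\circ$ $($resp.\ $\wh A^\circ)$.
\end{lemma}

\begin{proof}
The dual of $P\otimes E$ has slopes $\geq0$, so it has a $\vp$-stable lattice. The dual lattice $\Lambda$ satisfies $\Lambda\subseteq\vp^*\Lambda$ and hence is $\psi$-stable. The module $P^\circ:=P\cap\Lambda$ is bounded in a direct summand of a finite free module, so it is finitely generated. The last assertion follows from \eqref{decomp}.
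\end{proof}

\begin{lemma}\label{dr}
Let $M$ be a convergent $\nabla$-module over $A$. Then the norm of $\binom{\theta}{\alpha}$ on $\wh M$ is bounded by a polynomial in $|\alpha|$.
\end{lemma}

\begin{proof}
The theorem of Dwork and Robba (\cite{dr80}, \cite[IV.3]{dgs}) says the following. Let $Y'=GY$ be a system of rank $r$ over the Gauss completion of a rational function field in one variable, with generic radius of convergence $1$. If we write $Y^{(m)}=G_mY$, then $|G_m/m!|=O(m^{r-1})$. We apply it to $M\otimes E$ and the variable $x_i$, putting the other variables in the field of constants. By the Leibniz rule, $\binom{\theta_i}{m}=x_i^m\partial_i^m/m!$ has norm $O(m^{r-1})$. Now take the product over $i$.
\end{proof}

\begin{lemma}\label{mahler}
Let $N$ be a unit-root $(\vp,\nabla)$-module over $\wh A$. Then each $\binom{\theta}{\alpha}$ has norm at most $1$ on $N$. For $n\in\N$ and $\beta\in\N^d$, we have on $N$
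$$\vp^n\theta^\beta\psi^n=\sum_{\alpha}c_\alpha\tbinom{\theta}{\alpha}
\qquad\text{with } c_\alpha\in\Z,\quad |c_\alpha|\leq p^{d+|\beta|}\,p^{-|\alpha|/q^n}.$$
\end{lemma}

\begin{proof}
For a continuous function $h:\Z_p^d\to K$, let $h_m$ be the operator which multiplies the summand $x^{-\gamma}\vp^m(N)$ $(\gamma\in\Gamma_m)$ by $h(-\gamma)$. Its norm is at most $\sup|h|$. We have
\begin{equation}\label{summand}
\theta_i(x^{-\gamma}\vp^m(u))=x^{-\gamma}\vp^m((q^m\theta_i-\gamma_i)u),
\end{equation}
and $\theta_i$ is bounded on $N$. So $h_m\to h(\theta)$ if $h$ is a polynomial, and the first assertion follows. Now put $Q:=q^n$, and let $h(z)$ be $(z/Q)^\beta$ on $Q\Z_p^d$ and $0$ elsewhere. The same computation shows that $h_m\to\vp^n\theta^\beta\psi^n$. Hence the formula holds with the Mahler coefficients $c_\alpha$ of $h$.

To bound them we may assume $d=1$. Let $S$ be the shift $z\mapsto z+1$, so that $c_\alpha=((S-1)^\alpha h)(0)$. We have $(S^Q-1)^{\beta+1}h=0$ and $(S-1)^Q\equiv S^Q-1 \bmod p$. Therefore $v_p(c_\alpha)\geq\lfloor\alpha/Q\rfloor-\beta$.
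\end{proof}

Finally, a \emph{chart} of a smooth variety $X$ of dimension $d$ is a dense open subset $U$ together with a finite \'etale morphism $f:U\to\G_m^d$. Every closed point lies in a chart. Indeed, by \cite[Theorem 2]{kedlayamore} it has a neighborhood which is finite \'etale over $\Af^d$. Composing with $x_i\mapsto x_i^{q^m}-x_i+1$ for a suitable $m$, we can send the point to $(1,\dots,1)$, and then we restrict to $\G_m^d$.

The Monsky--Washnitzer $K$-algebra $B$ of a chart is finite \'etale over $A$, and $\vp$, $\theta_i$ extend to it uniquely. Overconvergent (resp.\ convergent) $F$-isocrystals on $U$ are the same as $(\vp,\nabla)$-modules over $B$ (resp.\ $\wh B$), by \cite[\S2]{berthelot}. We regard them as modules over $A$ (resp.\ $\wh A$). This multiplies ranks by $\deg f$ and does not change the set of slopes. In the same way, an overconvergent isocrystal on $U$ gives a convergent $\nabla$-module over $A$.

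\section{The Dwork operator and overconvergence}

Let $P$ be a $(\vp,\nabla)$-module over $\wh A$. For an $O_K$-submodule $W\subseteq P$, we put
$$\Psi(W):=\sum_{\gamma\in\Gamma_1}\psi(x^\gamma W),\qquad\text{so that}\qquad
\Psi^n(W)=\sum_{\gamma\in\Gamma_n}\psi^n(x^\gamma W).$$
Let $P^\sharp$ be the union of the compact $O_K$-submodules $W$ with $\Psi(W)=W$. For a unit-root $(\vp,\nabla)$-module $N$ over $\wh A$, we define its \emph{hull} by
$$H(N):=\sum_{\beta\in\N^d}A\cdot\theta^\beta N^\sharp\ \subseteq\ N.$$
By a \emph{model} of $N$ we mean an $A$-submodule $P\subseteq N$ which generates $N$ over $\wh A$ and which is a $(\vp,\nabla)$-module over $A$ for the operators of $N$. The rank of a model can be larger than that of $N$. If $P'$ is a $(\vp,\nabla)$-module over $A$ and $\wh{P'}\to N$ is a surjective morphism, then the image of $P'$ is a model. The aim of this section is the following theorem.

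\begin{theorem}\label{hull}
Let $N$ be a unit-root $(\vp,\nabla)$-module over $\wh A$.
\begin{enumerate}
\item[(1)] If $H(N)$ is finitely generated over $A$, it is a model of $N$.
\item[(2)] Every model $P$ contains $H(N)$, and the kernel of $\wh P\to N$ has negative slopes.
\item[(3)] If $N$ comes from a chart with algebra $B$ and $H(N)$ is finitely generated, then $H(N)$ is a $B$-submodule of $N$.
\end{enumerate}
\end{theorem}

Statements like the one on slopes in (2) appear in \cite{tsuzukimin}, \cite{daddezio}. We give a direct proof. First we need a lemma, which will also be used in the next section.

\begin{lemma}\label{approx}
Let $P$ be a $(\vp,\nabla)$-module over $\wh A$ with slopes $\leq0$, generated by $e_1,\dots,e_m$. Let $w\in P^\sharp$ and $s>0$. Then there are Laurent polynomials $a_{j,n}$ with
$$\sup_{j,n}\|a_{j,n}\|_{s/q^n}<\infty,\qquad \lim_{n\to\infty}\psi^n\Big(\sum_ja_{j,n}e_j\Big)=w.$$
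\end{lemma}

\begin{proof}
By Lemma \ref{lattice}, there is a norm on $P$ for which $\psi$ has norm at most $1$. Take a compact $W\ni w$ with $\Psi(W)=W$. The submodule $\sum_j\wh A^\circ e_j$ is open and $W$ is compact. So there are $C>0$ and $\epsilon_n\to0$ such that every element of $W$ lies within $\epsilon_n$ of an element $\sum_ja_je_j$, where $|a_j|\leq C$ and only the $x^\gamma$ with $|\gamma|\leq q^n$ occur in $a_j$. Write $w=\psi^n(\sum_{\gamma\in\Gamma_n}x^\gamma w_\gamma)$ with $w_\gamma\in W$, and replace each $w_\gamma$ by such an element. The resulting coefficients satisfy $\|a_{j,n}\|_{s/q^n}\leq Ce^{(d+1)s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hull}]
We argue in five steps.
\step{1} Let $P$ be a $(\vp,\nabla)$-module over $\wh A$ with slopes $\leq0$. We prove that the slopes are negative if $P^\sharp=0$, and that $P^\sharp$ generates $P$ if $P$ is unit-root.

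Take $P^\circ$, $u_j$, $b_{jl}$ as in Lemma \ref{lattice}, with $\vp^*P^\circ=P^\circ$ in the unit-root case. By the degree of a Laurent polynomial we mean the largest $|\gamma|$ occurring in it. For $m\geq1$, choose $d_m\geq dq$ which bounds the degrees of all the $b_{jl}$ modulo $\pi^m$. Let $T$ be the set of sums $\sum_ja_ju_j$ in which each $a_j\in\wh A^\circ$ has degree at most $2d_m$ modulo $\pi^m$ for every $m$. It is a compact $O_K$-module containing the $u_j$. The formula
$$\psi\Big(x^\gamma\sum_ja_ju_j\Big)=\sum_{j,l}\psi(x^\gamma a_jb_{jl})u_l$$
shows that $\Psi(T)\subseteq T$, because $(dq+3d_m)/q\leq2d_m$. Put $W:=\bigcap_n\Psi^n(T)$. By compactness, $\Psi(W)=W$, and $\Psi^n(T)\subseteq W+\pi P^\circ$ for large $n$. Applying \eqref{decomp} to the $u_j$, we obtain
$$P^\circ\subseteq\wh A^\circ\vp^n(W)+\pi\wh A^\circ\vp^n(P^\circ).$$
If $W=0$, this says that the slopes are negative. If $P$ is unit-root, Nakayama's lemma shows that $\vp^n(W)$ generates $P^\circ$. Since $\vp$ is faithfully flat, so does $W$.

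\step{2} Let $P$ be a $(\vp,\nabla)$-module over $A$ with slopes $\leq0$ and let $\wh P\to N'$ be a surjective morphism. We prove that $N'^\sharp$ lies in the image of $P$.

Take $u_j$ and $b=(b_{jl})$ as in Lemma \ref{lattice}, and take $s>0$, $C\geq1$ with $\|b\|_s\leq C$. Put $b^{(n)}:=b\,\vp(b)\cdots\vp^{n-1}(b)$, so that $u_j=\sum_lb^{(n)}_{jl}\vp^n(u_l)$. Since $|b|\leq1$, \eqref{norms} gives
$$\|b^{(n)}\|_{s/q^n}\leq\prod_{i=1}^n\|b\|_{s/q^i}\leq\prod_{i=1}^nC^{1/q^i}\leq C.$$
For $w\in N'^\sharp$, take $a_{j,n}$ as in Lemma \ref{approx} for the images of the $u_j$. Then
$$\psi^n\Big(\sum_ja_{j,n}u_j\Big)=\sum_l\psi^n\Big(\sum_ja_{j,n}b^{(n)}_{jl}\Big)u_l.$$
The coefficients on the right are bounded for $\|\cdot\|_s$. So a subsequence converges to an element of $P$, and this element maps to $w$.

\step{3} We prove (1). Put $H:=H(N)$. It is stable under the $\theta_i$, and it generates $N$ by Step 1. Write $a\in A$ as $\sum_{\gamma\in\Gamma_1}x^\gamma\vp(a^{(\gamma)})$ with $a^{(\gamma)}\in A$. For $w\in N^\sharp$ we have
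$$\psi(a\,\theta^\beta w)=\sum_\gamma a^{(\gamma)}(q\theta-\gamma)^\beta\psi(x^\gamma w)\in H.$$
So $H$ is $\psi$-stable, and \eqref{decomp} gives $H\subseteq A\vp(H)\cong\vp^*H$. This is an inclusion of $\nabla$-modules of the same rank. Its cokernel is projective of rank $0$, and hence it is an equality.

\step{4} We prove (2). Let $J$ be the kernel of $\wh P\to N$, so that $J\cap P=0$. Assume that $J$ has a slope $\geq0$. Then the largest slope of $J$ is also the largest slope of $P$. After a totally ramified extension of $K$, we can multiply the Frobenius of $P$ by a constant so that this slope becomes $0$. Then $J^\sharp\neq0$ by Step 1, while $J^\sharp\subseteq\wh P^\sharp\subseteq P$ by Step 2. This is a contradiction. So $J$ has negative slopes. In particular, Step 2 applies to the original map $\wh P\to N$. It gives $N^\sharp\subseteq P$, and hence $H(N)\subseteq P$.

\step{5} We prove (3). Note that $B$ is a unit-root $(\vp,\nabla)$-module over $A$ and that $P:=BH$ is a model. As $\wh H\to N$ is onto, $P/H$ has negative slopes by (2). Multiplication defines a morphism of $(\vp,\nabla)$-modules
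$$P\lra\Hom_A(B,P/H),$$
whose kernel is $H':=\{u\in P\mid Bu\subseteq H\}$. So $P/H'$ has negative slopes, and the unit-root quotient $N/\wh AH'$ of $\wh P/\wh{H'}$ vanishes. Thus $H'$ is a model. By (2) it contains $H$, which means that $BH\subseteq H$.
\end{proof}

\section{Finiteness of the hull}

This section is devoted to the following theorem. Note that $M$ has no Frobenius structure.

\begin{theorem}\label{finite}
Let $N$ be a unit-root $(\vp,\nabla)$-module over $\wh A$. Let $M$ be a convergent $\nabla$-module of rank $r$ over $A$ and let $\iota:\wh M\to N$ be a horizontal surjection. Then $H(N)$ is a finitely generated $A$-module of rank at most $r$.
\end{theorem}

The elements of $N^\sharp$ are limits of elements of $\psi^n(\iota(M))$, and among such elements there are linear relations given by Wronskians. The difficulty is to keep the normalized relations uniformly overconvergent as $n\to\infty$. We achieve this only along a subsequence, which is enough.

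\begin{proof}
We may assume $r\geq1$. The letter $C$ denotes positive constants which do not depend on $n$ or on the indices $\alpha,I,J$ below.
\step{1} We begin with an estimate for Wronskians. Fix generators $e_1,\dots,e_m$ of $M$ and a nonzero linear form $\delta:\bigwedge^rM\to A$. Put $e_{\alpha,j}:=\binom{\theta}{\alpha}e_j$. For a tuple $I=((\alpha_1,j_1),\dots,(\alpha_l,j_l))$, we put
$$e_I:=e_{\alpha_1,j_1}\wedge\dots\wedge e_{\alpha_l,j_l},\qquad |I|:=|\alpha_1|+\dots+|\alpha_l|.$$
Letting $I$ run through the tuples of length $r$, we define
$$D_n:=\sup_I|\delta(e_I)|\,p^{-|I|/q^n}.$$
The sequence $D_n$ is positive and nondecreasing, and we scale $\delta$ so that $D_0\geq1$. By Lemma \ref{dr}, $|\delta(e_I)|$ is bounded by a polynomial in $|I|$. Hence $D_n$ grows at most exponentially in $n$. Therefore there is an infinite set $\Sigma\subseteq\N$ such that
\begin{equation}\label{doubling}
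D_{n+1}\leq CD_n\qquad(n\in\Sigma).
\end{equation}

Express each $\theta_ie_j$ as an $A$-linear combination of the generators. Since $|1/\alpha!|\leq p^{|\alpha|}$, the Leibniz rule gives $s_0>0$ and $\rho>1$ with $\|\delta(e_I)\|_{s_0}\leq\rho^{|I|+1}$ for all $I$. Choose $\epsilon\in(0,1)$ with $\rho^\epsilon\leq p^{1/2}$, and put $s:=\epsilon s_0$. We also have $|\delta(e_I)|\leq D_{n+1}p^{|I|/q^{n+1}}$, where the right side is at least $1$. The first inequality of \eqref{norms}, with $\lambda=\epsilon/q^n$, now yields
$$\|\delta(e_I)\|_{s/q^n}\leq D_{n+1}\,p^{|I|/q^{n+1}}\,p^{(|I|+1)/(2q^n)}.$$
Using $q\geq2$ and \eqref{doubling}, we obtain
\begin{equation}\label{key}
\|\delta(e_I)\|_{s/q^n}\leq CD_n\,p^{|I|/q^n}\qquad(n\in\Sigma).
\end{equation}

\step{2} By an \emph{approximation} of $u\in N$ we mean a sequence $y=(y_n)$ in $\wh M$ such that $|\iota(y_n)-\vp^n(u)|\to0$ and
\begin{equation}\label{adm}
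y_n=\sum_{\alpha,j}a_{\alpha,j,n}\,e_{\alpha,j},\qquad \|a_{\alpha,j,n}\|_{s/q^n}\leq Cp^{-|\alpha|/q^n}.
\end{equation}
(Such a series converges by Lemma \ref{dr}.) In this step we prove that $\theta^\beta w$ has an approximation for all $w\in N^\sharp$ and $\beta\in\N^d$.

By Lemma \ref{approx}, there are $v_n=\sum_ja_{j,n}e_j\in M$ with $\|a_{j,n}\|_{s/q^n}\leq C$ and $\psi^n(\iota(v_n))\to w$. Take the $c_\alpha$ of Lemma \ref{mahler} for $n$ and $\beta$, and put
$$y_n:=\sum_\alpha c_\alpha\tbinom{\theta}{\alpha}v_n
=\sum_{\alpha,j}\Big(\sum_{\kappa\in\N^d}c_{\alpha+\kappa}\tbinom{\theta}{\kappa}a_{j,n}\Big)e_{\alpha,j}.$$
The bound on $c_\alpha$ and \eqref{norms} give \eqref{adm}. Moreover $\iota(y_n)=\vp^n(\theta^\beta\psi^n\iota(v_n))$. Since $\vp$ is isometric on $N$, we have $|\iota(y_n)-\vp^n(\theta^\beta w)|\to0$.

\step{3} Next we choose a common denominator. Let $y^1,\dots,y^t$ $(0\leq t\leq r)$ be approximations of some elements of $N$, and let $J$ be a tuple of length $r-t$. We put
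$$\Delta_n(y^1,\dots,y^t;J):=\delta(y^1_n\wedge\dots\wedge y^t_n\wedge e_J)\in\wh A.$$
Expand it by \eqref{adm} and apply \eqref{key} to each term. The series converges in $\wh A$ and the balls for $\|\cdot\|_{s/q^n}$ are closed, so
\begin{equation}\label{minor}
\|\Delta_n(y^1,\dots,y^t;J)\|_{s/q^n}\leq CD_n\,p^{|J|/q^n}\qquad(n\in\Sigma),
\end{equation}
where $C$ depends on $y^1,\dots,y^t$. Define
$$\mu_n(y^1,\dots,y^t):=D_n^{-1}\sup_J|\Delta_n(y^1,\dots,y^t;J)|\,p^{-|J|/q^n}.$$
It equals $1$ when $t=0$. Let $t\leq r$ be the largest integer for which there are approximations $y^1,\dots,y^t$ such that $\mu_n(y^1,\dots,y^t)$ does not tend to $0$ along $\Sigma$. Fix them, and let $u_1,\dots,u_t$ be the elements which they approximate.

Then there are $\eta>0$, an infinite set $\Sigma'\subseteq\Sigma$ and tuples $J_n$ such that $\Delta_{0,n}:=\Delta_n(y^1,\dots,y^t;J_n)$ satisfies
\begin{equation}\label{lower}
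|\Delta_{0,n}|\geq\eta D_n\,p^{|J_n|/q^n}\qquad(n\in\Sigma').
\end{equation}
Take $\xi_n\in K$ with $|\xi_n|=|\Delta_{0,n}|$. By \eqref{decomp}, there is $\gamma_n\in\Gamma_n$ with $|\psi^n(x^{\gamma_n}\Delta_{0,n})|=|\xi_n|$. On $\wh A$ and on $N$, we define
$$\ell_n(z):=\xi_n^{-1}\psi^n(x^{\gamma_n}z).$$
We have $|\ell_n(\Delta_{0,n})|=1$, and $\|\ell_n(\Delta_{0,n})\|_s\leq C$ by \eqref{norms}, \eqref{minor} and \eqref{lower}. After shrinking $\Sigma'$, the sequence $\ell_n(\Delta_{0,n})$ therefore converges to an element $a_0\in A$ with $|a_0|=1$.

\step{4} We prove that
\begin{equation}\label{denominator}
a_0u_0\in Au_1+\dots+Au_t
\end{equation}
for every $u_0\in N$ which has an approximation $y^0$. For $0\leq l\leq t$, let $\Delta_{l,n}$ be $\Delta_n(y^0,\dots,y^t;J_n)$ with $y^l$ omitted. For $l=0$ this agrees with the previous notation. Cramer's identity for $r+1$ elements of a module of rank $r$ reads
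$$\sum_{l=0}^t(-1)^l\Delta_{l,n}\,y^l_n=\sum_{(\alpha,j)\in J_n}\pm\,\Delta_n(y^0,\dots,y^t;J_n\setminus(\alpha,j))\,e_{\alpha,j}.$$
If $t=r$, the right side is an empty sum. If $t<r$, then $\mu_n(y^0,\dots,y^t)\to0$ along $\Sigma$ by the maximality of $t$. So, by \eqref{lower}, the coefficients on the right have absolute value $o(|\xi_n|)$ along $\Sigma'$. The elements $\iota(e_{\alpha,j})$ are bounded in $N$ by Lemma \ref{mahler}, and $|\Delta_{l,n}|\leq C|\xi_n|$ by \eqref{minor} and \eqref{lower}. Applying $\iota$, we obtain
$$\Big|\sum_{l=0}^t(-1)^l\Delta_{l,n}\,\vp^n(u_l)\Big|=o(|\xi_n|).$$
Now we apply $\ell_n$ and find that
$$\sum_{l=0}^t(-1)^l\ell_n(\Delta_{l,n})\,u_l\lra0\qquad(n\in\Sigma').$$
As in Step 3, $\|\ell_n(\Delta_{l,n})\|_s\leq C$. So all the coefficients converge to elements of $A$ along a subsequence, and the limit for $l=0$ is $a_0$. This proves \eqref{denominator}.

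By Step 2 and \eqref{denominator}, multiplication by $a_0$ maps $H(N)$ into $Au_1+\dots+Au_t$. This map is injective because $N$ is torsion-free. Since $A$ is noetherian and $t\leq r$, the theorem follows.
\end{proof}

\section{The criterion for geometricity}

Let $\cL$ be a unit-root convergent $F$-isocrystal on a smooth variety $X$. For a chart $U$, we denote by $N_U$ the $(\vp,\nabla)$-module of $\cL^\vee|_U$. We can now state the main result.

\begin{theorem}\label{main}
For $r\in\N$, the following conditions are equivalent.
\begin{enumerate}
\item[(1)] There are an overconvergent $F$-isocrystal $\cE$ on $X$ of rank at most $r$ and an injection $\cL\hra\wh\cE$ of convergent $F$-isocrystals whose cokernel has positive slopes at every point.
\item[(2)] Zariski locally on $X$, there are an overconvergent isocrystal $\cM$ of rank at most $r$ and an injection $\cL\hra\wh\cM$ of convergent isocrystals.
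\item[(3)] $X$ is covered by charts $f:U\to\G_m^d$ for which $H(N_U)$ is a finitely generated $A$-module of rank at most $r\deg f$.
\end{enumerate}
\end{theorem}

\begin{proof}
It is clear that (1) implies (2). Assume (2), and let $U$ be a chart on which $\cM$ is defined. Then $\cM^\vee$ gives a convergent $\nabla$-module over $A$ of rank at most $r\deg f$, whose completion maps onto $N_U$. So (3) follows from Theorem \ref{finite}.

Assume (3), with finitely many charts $U_i$. By Theorem \ref{hull} (1) and (3), $H(N_{U_i})$ defines an overconvergent $F$-isocrystal $\cH_i$ on $U_i$ of rank at most $r$, with a surjection $\wh\cH_i\to\cL^\vee|_{U_i}$. Choose a chart $V\subseteq\bigcap_iU_i$. The image of $\cH_i|_V$ in $N_V$ is a model, so it contains $H(N_V)$ by Theorem \ref{hull} (2). Hence $H(N_V)$ is finitely generated, and it defines an overconvergent $F$-isocrystal $\cH_V$ on $V$ which is a subquotient of each $\cH_i|_V$.

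By (F2), $\cH_V$ extends to each $U_i$. By (F1), these extensions glue to an overconvergent $F$-isocrystal $\cH$ on $X$, and the map $\wh\cH_V\to\cL^\vee|_V$ extends to $\wh\cH\to\cL^\vee$. This map is surjective because it is so on $V$. Its kernel has negative slopes at every point, by Theorem \ref{hull} (2) and (F3). Thus $\cE:=\cH^\vee$ satisfies (1).
\end{proof}

The hull also tells us how to recover $\cE$ from $\cL$.

\begin{corollary}\label{recover}
Assume that $\cL$ is geometric, and let $\cE_{\min}$ be an object of smallest rank as in Theorem \ref{main} $(1)$.
\begin{enumerate}
\item[(1)] For every chart $U$, the module of $\cE_{\min}^\vee|_U$ is $H(N_U)$.
\item[(2)] $\cE_{\min}$ is a subquotient of every overconvergent $F$-isocrystal $\cE$ such that $\cL$ is a subobject of $\wh\cE$. In particular $\cE\cong\cE_{\min}$ if $\cE$ is irreducible and $\cL\neq0$.
\item[(3)] The rank of $\cE_{\min}$ is the smallest rank of an overconvergent isocrystal $\cM$ on $X$ such that the isocrystal $\cL$ embeds in $\wh\cM$.
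\end{enumerate}
\end{corollary}

\begin{proof}
For $\cE$ as in (2), Theorem \ref{hull} shows that $H(N_U)$ is a subquotient of $\cE^\vee|_U$. By (F2) it extends to a subquotient of $\cE^\vee$. As in the last paragraph of the preceding proof, $\cL$ is the unit-root part of the dual of this extension. For $\cE=\cE_{\min}$, the minimality of the rank gives (1), and then (2) follows. Assertion (3) is contained in Theorem \ref{main}.
\end{proof}

\begin{remark}\label{example}
The connection in which $\cL$ is embedded need not have a Frobenius structure. Put $a:=\sum_{i\text{ even}}p^{i^2}$, $b:=\sum_{i\text{ odd}}p^{i^2}$ (with $i\geq0$) and $f:=\sum_n\binom an\binom bnx^n$. If $j^2<\lfloor\log_pn\rfloor\leq(j+1)^2$, then one of the two binomial coefficients is divisible by $p^{2j+3}$, by Kummer's rule. So $f\in\Z_p\langle x\rangle$. Hence the completion of the hypergeometric connection with parameters $(-a,-b;1)$ on $\Af^1\setminus\{0,1\}$ maps onto the trivial unit-root object. This algebraic connection is irreducible. It has no Frobenius structure, since its Wronskian $x^{-1}(1-x)^{a+b-1}$ has an irrational exponent.
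\end{remark}

On a dense open subset, the convergence of $\cM$ can be dropped as well. The next theorem applies in particular to algebraic connections on the generic fiber of a lift of $X$.

\begin{theorem}\label{holonomic}
Assume that $X$ is affine. Let $M$ be a projective module of rank $r$ with an integrable connection over a Monsky--Washnitzer algebra of $X$. If there is a horizontal injection of $\cL$ into the completion of $M$, then the conditions of Theorem \ref{main} hold on a dense open subset of $X$.
\end{theorem}

\begin{proof}
Fix a chart $U$. Let $F^\dagger$ be the union of the weakly completed localizations of its algebra, taken over the dense principal open subsets of $U$. It is a discretely valued field. We denote its ring of integers by $O^\dagger$ and its completion by $F$. The operators $\vp,\psi,\theta_i$ and the formulas \eqref{decomp}, \eqref{summand} extend to $F^\dagger$ and to $N_F:=N_U\otimes F$, and $\theta_i$ has norm at most $1$ on $N_F$. Let $M'$ be the image of $M^\vee\otimes F^\dagger$ in $N_F$. Our task is to show that $M'$ is convergent. We fix $i$ and write $\theta$ for $\theta_i$.

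\step{1} We prove that a finite-dimensional $\theta$-stable $F^\dagger$-subspace of $N_F$ has a $\theta$-stable lattice. This is a variant of the Hensel lemma for differential operators of Dwork and Robba \cite{dr77}. It suffices to show that the minimal monic equation of each element $v$ has coefficients in $O^\dagger$.

Let $m$ be the order of this equation. Divide it by the last of its coefficients of maximal absolute value. It takes the form $(L_0+\pi L_1)v=0$, where $L_0,L_1\in O^\dagger[\theta]$ have order at most $m$ and $L_0$ is monic of order $t$. Assume $t<m$, and choose $\rho>1$ with $|\pi|\rho^{m+1}<1$. There is a $\theta$-stable Banach algebra $B'\subseteq F^\dagger$, with norm $\|\cdot\|\geq|\cdot|$, in which the operator $\theta$ and the coefficients of $L_0,L_1$ have norm at most $\rho$. To get it, write a weakly complete $O_K$-algebra containing the coefficients as a quotient of $O_K[z_1,\dots,z_e]^\dagger$, lift $\theta$ and the coefficients, and take the image of the Tate algebra of a radius slightly larger than $1$.

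The norm $\|\sum b_j\theta^j\|:=\max_j\|b_j\|\rho^j$ on $B'[\theta]$ is submultiplicative, and $\|L_0\|=\rho^t$. So any $G\in B'[\theta]$ can be written as $G=QL_0+G'$, with $G'$ of order less than $t$ and $\|Q\|,\|G'\|\leq\|G\|$. Then
$$Gv=G'v-\pi QL_1v,\qquad \|\pi QL_1\|\leq|\pi|\rho^{m+1}\|G\|.$$
Starting from $G=\theta^t$ and iterating, we get $\theta^tv=G_\infty v$ with $G_\infty\in B'[\theta]$ of order less than $t$. This contradicts the minimality of $m$. So $t=m$, as required.

\step{2} Let $n\in\N$. The space $\psi^n(M')$ is finite-dimensional over $F^\dagger$ and $\theta$-stable, so it has a $\theta$-stable lattice $\Lambda$ by Step 1. The finitely generated $O^\dagger$-module
$$\Lambda':=\bigoplus_{\gamma\in\Gamma_n}x^{-\gamma}\vp^n(\Lambda)$$
spans a space containing $M'$, by \eqref{decomp}. Let $j$ run through $q^n$ consecutive integers. By \eqref{summand}, $\prod_j(\theta-j)$ acts on the summand of index $\gamma$ through $\prod_j(q^n\theta-\gamma_i-j)$. This polynomial is divisible by $(q^n)!$ in $\Z_p[\theta]$. Since $v_p((q^n)!)=(q^n-1)/(p-1)$ and $v_p(m!)\leq m/(p-1)$, the norm of $\binom{\theta}{m}$ on $M'$ is $O(p^{m/q^n})$ as $m\to\infty$.

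This holds for all $n$ and $i$. Choose a basis of $M'$ consisting of images of elements of $M^\vee$. Over the algebra of a small enough open subset, it spans a module with convergent connection, of rank at most $r$, whose completion maps onto $\cL^\vee$. On any chart inside this open subset, Theorem \ref{finite} gives condition (3) of Theorem \ref{main}.
\end{proof}

\section{Two applications}

In this section we use the following consequence of the work of Abe \cite{abe} and Lafforgue \cite{lafforgue}. An irreducible overconvergent $\ol\Q_p$-$F$-isocrystal on an open subset of $\Af^1_k$ is a constant twist of one whose determinant has finite order. There are only countably many of the latter. Each of them has an $\ell$-adic companion, and its Frobenius eigenvalues are algebraic numbers all of whose complex absolute values are $1$.

Let $f\in1+xO_K[[x]]$. We say that $f$ has the \emph{Dwork property} if
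$$u(x):=f(x)/f(x^q)$$
lies in the $p$-adic completion of $O_K[x,1/g]$ for some $g\in1+xO_K[x]$. For $q=p$, this follows from Dwork's congruences
$$f(x)/f(x^p)\equiv f_{n+1}(x)/f_n(x^p)\mod p^{n+1}\qquad(n\geq0),$$
where $f_n$ is the truncation of $f$ in degrees less than $p^n$. Let $a$ be a closed point of $\Af^1_k$ with $g(a)\neq0$, and let $[a]$ be a Teichm\"uller lift of it. The unit root of $f$ at $a$ is
$$\lambda_a:=\prod_{0\leq i<\deg a}u([a]^{q^i}).$$

\begin{theorem}\label{weil}
Assume that $f$ has the Dwork property and satisfies a homogeneous linear differential equation of order $r$ over $K(x)$. Then there are a dense open subset $U\subseteq\Af^1_k$, an overconvergent $F$-isocrystal $\cE$ on $U$ of rank at most $r$ and an integer $w$ with the following property. For every closed point $a\in U$, $\lambda_a$ is the unique unit eigenvalue of Frobenius on $\cE_a$, and it is an algebraic number all of whose complex absolute values are $q^{w\deg a/2}$.
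\end{theorem}

\begin{proof}
Enlarging $g$, we may assume that $u$ is a unit in the completion of $O_K[x,1/g]$. We have $f'/f=\sum_{i\geq0}q^ix^{q^i-1}\vp^i(u'/u)$. So $N:=K\langle x,1/g\rangle\cdot f$ is a unit-root $F$-isocrystal of rank one, with $\vp(f)=u^{-1}f$. Its dual $\cL$ has Frobenius eigenvalue $\lambda_a$ at $a$. On a dense open subset, the differential equation defines a connection of rank $r$ whose completion maps onto $N$. So Theorem \ref{holonomic} gives $\cE$ on some $U\subseteq\G_m$.

Over $\ol\Q_p$, $\cL$ embeds in $\wh{\cE'}$ for some irreducible subquotient $\cE'$ of $\cE$. Write $\cE'$ as the twist by a constant $c$ of an object $\cE_0$ with determinant of finite order. It remains to see that $c$ is a Weil number of integral weight.

Since $f\in O_K[[x]]^\times$, the object $\cL$ has a nonzero horizontal section fixed by Frobenius over the Amice ring at $0$. By \cite[5.1]{kedlayaff}, its image in $\cE'$ is defined over the bounded Robba ring. If $\cE'$ is constant, it is therefore trivial and all the $\lambda_a$ are $1$. Otherwise $H^0(U,\cE')=H^2_c(U,\cE')=0$. By Crew's exact sequence \cite[9.5]{crewfin}, the local section then gives a nonzero class in $H^1_c(U,\cE')$ fixed by Frobenius. By the trace formula, $c^{-1}$ is a reciprocal zero of the $L$-function of $\cE_0$, which is also that of its $\ell$-adic companion. So $c$ is a Weil number of integral weight by \cite[3.3.4]{deligne}.
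\end{proof}

Finally we show that condition (2) of Theorem \ref{main} cannot be replaced by a condition on ramification filtrations. There are geometric objects of rank one on $\G_m$ with infinite inertia at $\infty$. The unit-root part of the Kloosterman $F$-isocrystal of rank two is an example. Indeed, it is unramified at $0$ \cite[1.4]{tsuzukimin}. If its inertia at $\infty$ were finite, it would be an overconvergent subobject of an irreducible object, by \cite{tsuzukicurve} and \cite{kedlayaff}.

\begin{proposition}\label{ramification}
Let $\cL$ be a unit-root convergent $F$-isocrystal of rank one on $\G_m$ with infinite inertia at $\infty$. Then there is such an object $\cL'$ which is not geometric on any dense open subset and which has the following properties. Its inertia character at $0$ is that of $\cL$, and its inertia character at $\infty$ is obtained from that of $\cL$ by an automorphism of the local field. In particular, the towers of $\cL$ and $\cL'$ have the same ramification breaks.
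\end{proposition}

\begin{proof}
Put $t:=1/x$. By class field theory, a character of $\pi_1(\G_m)$ up to constant twist is the same as a pair of characters $\chi_0$ of $k[[x]]^\times$ and $\chi_\infty$ of $k[[t]]^\times$ whose product is trivial on $k^\times$. Let $(\chi_0,\chi_\infty)$ be the pair of $\cL$. For each element $\sigma$ of the profinite group $\mathrm{Aut}_k(k[[t]])$, the pair $(\chi_0,\chi_\infty\circ\sigma)$ defines an object $\cL_\sigma$.

Suppose that the orbit of $\chi_\infty$ is countable. By Baire's theorem its stabilizer is open. So, for some $m$, the stabilizer contains all the automorphisms $\sigma:t\mapsto t+t^mh$ with $h\in k[[t]]$. Then $\chi_\infty$ is trivial on all the elements $\sigma(1+t)/(1+t)$, and these fill up $1+t^mk[[t]]$. This is impossible, as $\chi_\infty$ has infinite image. So the orbit is uncountable.

On the other hand, a geometric object of rank one on an open subset of $\G_m$ is the unit-root part of an irreducible overconvergent $\ol\Q_p$-$F$-isocrystal. Hence there are only countably many of them up to constant twist, and we can take $\cL'=\cL_\sigma$ for a suitable $\sigma$.
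\end{proof}

\end{document}
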